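# Blow-up, non-uniqueness and optimal singular sets for parabolic and elliptic systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the bounds on singular sets which the linear theory of rough coefficients gives for smooth nonlinear systems are optimal, and that this theory does not improve in one space dimension. We construct a complex quasilinear heat equation on the line whose solution starts from smooth data, becomes discontinuous, and then continues in two ways in the energy class. For quasilinear parabolic systems in dimension $n\ge1$, the singular set can have parabolic dimension arbitrarily close to $n$. For minimizers of smooth uniformly convex functionals in dimension $n\ge3$, it can have dimension arbitrarily close to $n-2$. Both values match the classical upper bounds.

## 1. Introduction

This paper concerns the limits of the theory of
$$\partial_tu-\operatorname{div}(A(t,x)\nabla u)=0,\qquad x\in\mathbb R^n,\tag{1.1}$$
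with bounded, measurable, accretive coefficients, for complex equations and for systems. The energy theory of Lions was extended to rough data by tent space methods in [AMP19]. Auscher, Hou, Lorist and Rosén [AHLR26] recently obtained estimates on a whole scale of weighted tent spaces. Their ranges of exponents are governed by critical numbers $p_\pm(A)$ and $v_\pm(A)$, which lie strictly on either side of $2$. Mooney's examples [Moo21] show that nothing more can be said when $n\ge2$, and the discussion in [AHLR26, Section 6.4] leaves out $n=1$. The one-dimensional results in [DL26, Nie26] concern real equations, whose solutions are continuous by Nash's theorem.

Much of the interest in rough coefficients comes from nonlinear problems; see [AB26] for a recent instance. The basic ones are
$$\partial_tu=\operatorname{div}(A(u)\nabla u),\tag{1.2}$$
$$\partial_tu=\operatorname{div}\mathbf a(\nabla u),\tag{1.3}$$
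$$\operatorname{div}DF(\nabla u)=0,\tag{1.4}$$
where $u$ takes values in $\mathbb R^N$ and $A$, $D\mathbf a$, $D^2F$ are smooth and uniformly accretive. The last is the vectorial form of Hilbert's nineteenth problem.

The small gain of integrability above $2$ in the linear theory leads to partial regularity. For some $\delta>0$ depending on the system, the singular set has parabolic Hausdorff dimension at most $n-\delta$ for (1.2) [GG73, GS82], and Hausdorff dimension at most $n-2-\delta$ for (1.4) [GM68, Mor68, Gia83]. Solutions of (1.3) are smooth when $n\le2$ [NŠ91].

In these problems the coefficients are tied to the solution, so one may hope for more than the linear theory gives. The known counterexamples leave room for this hope. Blow-up for (1.2) is known for $n\ge3$ [SJ95] and for $n=2$ [Moo17]. The singular minimizers in [Neč77, ŠY00, ŠY02, MS16] are homogeneous maps and produce singular sets of dimension at most $n-3$. The size of the singular set is a long-standing question; see [Gia83, Min06]. The nowhere smooth solutions in [MRŠ05] rely on a weaker notion of ellipticity.

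We prove the following.

1. For $n=1$, all four critical numbers of a complex equation (1.1) can be arbitrarily close to $2$ (Theorem 2.3).
2. Regularity and uniqueness both fail for (1.2) with smooth data when $n=1$ and $N=2$ (Theorem 2.4). The example is a single complex equation $\partial_tu=\partial_x(\mathfrak a(|u|)\partial_xu)$.
3. For every $n\ge1$, a solution of (1.2) with smooth periodic data can develop a singular set of any dimension in $(n-1,n)$ (Theorem 4.2).
4. For every $n\ge3$, a Lipschitz solution of (1.4) can have a singular set of any dimension in $(n-3,n-2)$. Solutions of (1.3) can develop such singular sets from smooth data (Theorem 5.3).

To our knowledge these statements are new. In the last one, we know of no earlier example with a singular set of positive dimension in $\mathbb R^3$.

As in [SJ95, Moo17], we prescribe the solution and then read off the equation. Section 2 uses the spiralling self-similar ansatz of [Moo17, Moo21]. On the line, we reduce it to steering a curve in the twice punctured plane. Non-uniqueness comes from two expanding profiles with the same trace, the mechanism proposed for Navier–Stokes in [JŠ15].

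The other examples are sums of rescaled copies of one function over the Whitney regions of a Cantor set of dimension $d<1$. Such a cascade was used by Scheffer [Sch87] for the Navier–Stokes inequality. To make the coefficients smooth functions of the solution, each copy carries a number that records its ancestry, as in the Smale–Williams solenoid. This is set up in Section 3. Section 4 transports energy down the cascade using Nash's twists [Nas54].

Section 5 starts from the idea of Šverák and Yan [ŠY00] of finding a quadratic null Lagrangian $\mathbf Q$ that is positive on differences of gradients. In the spirit of the form domination in [AHLR26], we split this form into a local term and a decay term:
$$\mathbf Q(\nabla u(X)-\nabla u(Y))=\bigl(1+O(L^{d-1})\bigr)\,|H(X)-H(Y)|^2 .\tag{1.5}$$
Here $H$ is a model map and $L$ is a large aperture. The decay comes from an averaged fundamental solution of an ultrahyperbolic operator. It beats the number of Whitney regions exactly in the range $d<1$ allowed by partial regularity.

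We use the following conventions.

- A field of complex numbers or real matrices is *uniformly accretive* if it is bounded and its real, respectively symmetric, part is bounded below by a positive constant. A smooth $F$ is *uniformly convex* if $D^2F$ is uniformly accretive.
- A *weak solution* is a distributional solution with $u,\nabla u\in L^2_{\rm loc}$. Its *singular set* is the complement of the largest open set on which it is smooth.
- The operators $\nabla$ and $\operatorname{div}$ act in $x$, and $\mathbb T=\mathbb R/2\pi\mathbb Z$.
- The symbols $\lesssim$ and $\eqsim$ denote inequality and comparability up to constants.

## 2. Self-similar solutions on the line

In this section $n=1$ and all functions are complex valued.

### 2.1. Reduction to plane curves

Fix $\beta\in\mathbb C\setminus\{0,1\}$ and a sign $\varepsilon=\pm1$. On the half-plane $\varepsilon t>0$, let
$$y=x/|t|^{1/2},\qquad v=|t|^{\beta/2}V(y),\qquad u=v_x=|t|^{(\beta-1)/2}W(y),\qquad W=V'.$$
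The equation $v_t=a(y)v_{xx}$, which implies $u_t=(au_x)_x$, is equivalent to
$$2aW'=\varepsilon(\beta V-yW).\tag{2.1}$$
We take $\psi=yV'/(\beta V)$ as the unknown and write a dot for $y\,d/dy$. With
$$U:=\dot\psi+\psi(\beta\psi-1),$$
logarithmic differentiation of $W=\beta\psi V/y$ and (2.1) give
$$\frac{\dot W}{W}=\frac U\psi,\qquad a=\varepsilon\,\frac{y^2(1-\psi)}{2U}.\tag{2.2}$$
Conversely, let $\psi$ be a smooth non-vanishing function of $y^2$ with $\psi(0)=1/\beta$, and let $C\ne0$. Then
$$V(y)=Cy\exp\int_0^y(\beta\psi(s)-1)\frac{ds}s\tag{2.3}$$
is smooth and odd. It solves (2.1) with $a$ given by (2.2), provided $U/y^2$ does not vanish.

**Definition 2.1.** A smooth curve $\psi$ in $\mathbb C\setminus\{0,1\}$, defined on a subinterval of $[0,\infty)$, is *admissible* if it satisfies the first of the inequalities
$$\varepsilon\operatorname{Re}\frac U{1-\psi}>0,\qquad \varepsilon\operatorname{Re}\frac U\psi>0,\tag{2.4}$$
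and *monotone* if it satisfies both. If the interval contains $0$, we require that $\psi$ be smooth in $y^2$ with $\psi(0)=1/\beta$, and at $y=0$ we read (2.4) with $U/y^2$ in place of $U$.

An *admissible arc* is a piecewise smooth $\gamma:[0,1]\to\mathbb C\setminus\{0,1\}$ with $\varepsilon|\gamma-1|'<0$. It is a *monotone arc* if also $\varepsilon|\gamma|'>0$. One-sided derivatives are included in these conditions.

By (2.2), admissible curves give $\operatorname{Re}a>0$. For monotone curves, $\varepsilon|W|$ has in addition a positive derivative with respect to $y^2$.

**Lemma 2.2.** *The following statements hold, and remain true with "monotone" in place of "admissible".*

1. *If $\gamma$ is an admissible arc, then $\gamma(k\log y)$ is piecewise an admissible curve for all large $k$.*
2. *If also $\gamma(0)=1/\beta$, then $\gamma(y^2)$ is admissible for small $y\ge0$.*
3. *Admissible curves with matching endpoints can be joined into one, by dilating their parameters and making an arbitrarily small change arbitrarily near the junction.*

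*Proof.* We have $\operatorname{Re}\frac{\gamma'}{1-\gamma}=-(\log|\gamma-1|)'$ and $\operatorname{Re}\frac{\gamma'}\gamma=(\log|\gamma|)'$. In the first case $U=k\gamma'+O(1)$, and in the second $U=3\gamma'(0)y^2+O(y^4)$. This proves 1 and 2.

The conditions (2.4) are invariant under dilations of $y$, open in $(\psi,\dot\psi)$, and convex in $\dot\psi$. They therefore survive local mollification of a corner, which proves 3. ∎

### 2.2. Critical numbers in dimension one

Let $\Gamma_A(t,s)$, $s\le t$, be the solution operators of (1.1) on $L^2$. Then $(p_-(A),p_+(A))$ is the largest open interval of exponents $p\in(1,\infty)$ for which they are uniformly bounded on $L^p$. The numbers $v_\pm(A)$ delimit the range in which the parabolic operator is invertible on the variational spaces of [AHLR26, Section 6.2]. We only need the inequalities $p_-\le v_-<2<v_+\le p_+$ from [AHLR26, Sections 6.2 and 6.4].

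**Theorem 2.3.** *Let $2<p<\infty$. There is a uniformly accretive $A:\mathbb R^{1+1}\to\mathbb C$ such that (1.1) has a solution on $\{t<0\}$ which extends smoothly to $\{t\le0\}\setminus\{(0,0)\}$ with $u(0,x)=|x|^{-1/p}$. Moreover,*
$$p'\le p_-(A)\le v_-(A)<2<v_+(A)\le p_+(A)\le p .$$

*Proof.* Take $\varepsilon=-1$ and $\beta=1-1/p$, so that $1<1/\beta<2$. Let $\gamma(s)=1+r(s)e^{i\pi s}$, where $r(0)=1/\beta-1$, $r'>0$ and $r(1)<1$. This is an admissible arc from $1/\beta$ to a point $\psi_1\in(0,1)$.

A real curve in $[\psi_1,1)$ is admissible if $\dot\psi<\psi(1-\beta\psi)$, hence if $\dot\psi<\psi_1/p$. We can thus continue from $\psi_1$ slowly towards $1$, with $\psi=1-c/y^2$ for large $y$ and some $c>0$. Lemma 2.2 gives an admissible curve on $[0,\infty)$.

By (2.2) and (2.3), $a$ and $y^{1/p}W$ are smooth functions of $y^{-2}$ near infinity. Their limits are $cp/2$ and a non-zero number, which we normalize to $1$. This proves the first claim, with $A=a(x/\sqrt{-t})$ for $t<0$. For $t>0$, put $A(t,x)=\overline{A(-t,x)}$.

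Let $\chi\in C_c^\infty(\mathbb R)$ equal $1$ near $0$. On $-1\le t<0$, the function $\chi u$ solves the equation with the bounded, compactly supported source $-Au_x\chi'-(Au\chi')_x$. If $\Gamma_A$ were uniformly bounded on $L^p$, Duhamel's formula would bound $\|\chi u(t)\|_p$ as $t\uparrow0$. This contradicts Fatou's lemma. Since $\Gamma_A(t,s)^*=\Gamma_A(-s,-t)$, uniform boundedness fails on $L^{p'}$ as well. ∎

### 2.3. The quasilinear Cauchy problem

**Theorem 2.4.** *There is a smooth, uniformly accretive $\mathfrak a:[0,\infty)\to\mathbb C$, equal to $1$ near $0$ and near $\infty$, such that*
$$\partial_tu=\partial_x\bigl(\mathfrak a(|u|)\,\partial_xu\bigr)$$
*has two bounded weak solutions $u_1,u_2$ on $\mathbb R^{1+1}$ with the following properties.*

1. *Both are smooth for $t\ne0$ and satisfy $|\partial_xu_j|\lesssim(|x|+|t|^{1/2})^{-1}$.*
2. *They coincide for $t\le0$, and all $x$-derivatives of $u_j(-1,\cdot)$ are bounded.*
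3. *$u_j(0,x)=|x|^{i/5}$, and $u_1(t,\cdot)\neq u_2(t,\cdot)$ for all $t>0$.*

**Remark 2.5.** We have $\int_I\int_{\mathbb R}|\partial_xu_j|^2\lesssim|I|^{1/2}$ for every time interval $I$. Starting from time $-1$, both gradients therefore lie in $L^2$ on finite time intervals and in the tent space $T^{\infty,2}$.

*Proof.* Let $\omega=1/5$ and $\beta=1+i\omega$, so that $|u|=|W|$.

*Step 1: matching at $t=0$.* For a curve $\psi=1/(1-ih)$ with real $h\neq0$, we compute $U=i\psi^2B$, where $B=\dot h+h+\omega$. Hence
$$\operatorname{Re}\frac U{1-\psi}=-\frac B{h(1+h^2)},\qquad\operatorname{Re}\frac U\psi=-\frac{hB}{1+h^2}.$$
Such a curve is monotone if $\varepsilon h<0$ and $B>0$.

In Steps 2 and 3, the curves will end with $h=-\varepsilon/y^2=-t/x^2$ after a dilation of $y$. We can then choose the constants in (2.3) so that, on both half-planes,
$$v=\beta^{-1}(x^2+it)^{\beta/2}\qquad\text{for }x>0\text{ and }|t|/x^2\text{ small}.$$
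In this region $|u|$ and $a=v_t/v_{xx}$ are smooth functions of $\tau=t/x^2$. At $\tau=0$ we have
$$u=x^{i\omega},\qquad\partial_\tau|u|=-\omega/2,\qquad a=1/(2\omega).\tag{2.5}$$

*Step 2: negative times.* Let $\varepsilon=-1$. Choose a smooth non-increasing function $g$ with $|g'|\le1$, equal to $5/26$ for $s\le1/4$ and to $-5/26$ for $s\ge3/4$. Then $0<s+gg'<1$ on $(0,1)$. So, as $s$ decreases from $25/26$ to $1/26$, the modulus of $s+ig(s)$ decreases and its distance to $1$ increases. This gives a monotone arc from $1/\beta$ to $1/(1-5i)$.

We continue as in Step 1. Let $h$ decrease from $5$ to $\omega/2$ with $\dot h>-\omega$, and then like a multiple of $y^{-2}$. Lemma 2.2 yields a monotone curve on $[0,\infty)$. Along it, $|W|$ decreases from some $R_+$ to $1$.

*Step 3: the first continuation.* Let $\varepsilon=1$. The map $\psi\mapsto(|\psi|,|\psi-1|)$ is a diffeomorphism from the open lower half-plane onto a convex set. Two points $\psi',\psi''$ of that half-plane are therefore joined by a monotone arc whenever
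$$|\psi'|<|\psi''|,\qquad|\psi'-1|>|\psi''-1|.\tag{2.6}$$

For small $\delta>0$, this applies to $\psi'=1/\beta$ and $\psi''=\psi_1:=(1-\delta+i\omega/2)/\beta$. Note that $\operatorname{Re}(\beta\psi_1)<1$ and $|\psi_1|<1$. Fix a short monotone curve in the lower half-plane, starting at $\psi_1$, along which these two inequalities persist. By (2.6), its endpoint is joined by a monotone arc to $1/(1-ih_0)$, for every small $h_0<0$. From there we let $h$ be a multiple of $y^{-2}$.

Join these pieces by Lemma 2.2 and consider
$$I=\int_0^\infty\operatorname{Re}(\beta\psi-1)\frac{dy}y .$$
The fixed short curve contributes a fixed negative amount. All other contributions can be made arbitrarily small. The initial piece from Lemma 2.2(2), used on $[0,y_0]$, gives $O(y_0^2)$. The last piece gives $O(|h_0|)$, and the arcs run at speed $k$ give $O(1/k)$. So we can arrange $I<0$. By (2.3), $|W|$ then increases from
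$$R_1=e^{-I}/|\beta|>1/|\beta|$$
to $1$.

Steps 1–3 define $u_1$, which is smooth away from the origin. By monotonicity and (2.5), its coefficient has the form $\mathfrak a(|u_1|)$, where $\mathfrak a\in C^\infty([R_1,R_+])$ and $\operatorname{Re}\mathfrak a>0$. Homogeneity gives $|\partial_x^ju_1|\lesssim_j(|x|+|t|^{1/2})^{-j}$.

*Step 4: the second continuation for large $y$.* Fix $R_*\in(1/|\beta|,R_1)$. Extend $\mathfrak a$ to a smooth uniformly accretive function, equal to $1$ on $[0,R_*]$ and near infinity. Put $P=\beta V/y$ and $D=P-W$, so that $\psi=W/P$. For $\varepsilon=1$ and $a=\mathfrak a(|W|)$, equation (2.1) becomes
$$P'=\frac{i\omega P-\beta D}y,\qquad D'=P'-\frac{y\,D}{2\mathfrak a(|P-D|)}.\tag{2.7}$$

Let $J\subset(R_*,|\beta|R_*)$ be a compact interval with $1$ in its interior. For $\rho\in J$ and large $Y$, solve (2.7) on $[Y,\infty)$ with $P(Y)=\rho$ and $D(Y)=\rho-R_*$. There is $c>0$, independent of $\rho$ and $Y$, such that
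$$|(y^{-i\omega}P)'|=|\beta||D|/y,\qquad|D|'\le-cy|D|+|P|/y.$$
As long as $|P|\le2$, it follows that
$$|D(y)|\lesssim e^{-c(y^2-Y^2)/2}+y^{-2},\qquad|P(y)|=\rho+O(Y^{-2}).$$
For large $Y$, these bounds thus hold for all $y\ge Y$, and $y^{-i\omega}P$ converges uniformly in $\rho$. By the intermediate value theorem, the limit has modulus $1$ for some $\rho\in J$. We fix this $\rho$.

Wherever $|P|-|D|=R_*$, in particular at $Y$, the quantity $|D|$ is bounded below independently of $Y$. At such points $(|P|-|D|)'\ge cy|D|-O(1/y)>0$. Consequently,
$$|W|\ge|P|-|D|>R_*\qquad\text{on }(Y,\infty).\tag{2.8}$$

*Step 5: the second continuation for small $y$.* We have $W(Y)=R_*$ and $W'(Y)>0$. So the solution of (2.7) extends slightly to the left of $Y$ with $a=1$, and there $\psi$ is a monotone curve.

The point $\psi_*=\psi(Y)=R_*/\rho$ lies in $(1/|\beta|,1)$. For small $\delta>0$, condition (2.6) holds for $1/\beta$ and $\psi_*-\delta(1+i)$. The segment from the latter point to $\psi(Y')$ is a monotone arc if $Y'<Y$ is close enough to $Y$. By Lemma 2.2, there is a monotone curve on $[0,Y]$ that agrees with $\psi$ near $Y$.

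This extends $W$ to a smooth even function whose modulus increases on $[0,Y]$ from some $R_0>0$ to $R_*$. Redefine $\mathfrak a$ on $[R_0,R_*]$ by $\mathfrak a(|W|)=a$. It still equals $1$ just below $R_*$. Extend it smoothly and accretively to $[0,R_0]$, with value $1$ near $0$. The change affects neither $u_1$ nor, by (2.8), the profile on $[Y,\infty)$.

Multiply $W$ by a unimodular constant so that $y^{-i\omega}W\to1$. Put $u_2=t^{i\omega/2}W(x/\sqrt t)$ for $t>0$ and $u_2=u_1$ for $t\le0$. The gradient bound follows from $|W'|\lesssim y|D|\lesssim1/y$. Both functions are bounded, solve the equation for $t\ne0$, and tend to $|x|^{i\omega}$ as $t\to0$ for $x\neq0$. Hence they are weak solutions across $t=0$. Finally, $|u_2(t,0)|=R_0<R_1=|u_1(t,0)|$ for $t>0$. ∎

## 3. Whitney sums

We now set up the geometry shared by the remaining constructions. Let $X=(t,x)\in\mathbb R^{1+n}$ and $|X|=\max\{|t|^{1/m},|x|\}$. We take $(n,m)=(1,2)$ in Section 4 and $(n,m)=(3,1)$ in Section 5.

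Fix $d\in(0,1)$ and let $\theta=2^{-1/d}<1/2$. Put
$$S_\pm(t,x)=(\theta^mt,\ \theta x\pm\tfrac12e_1).$$
For a finite word $w=w_1\cdots w_j$ in the letters $\pm$, let $|w|=j$ and $S_w=S_{w_1}\circ\dots\circ S_{w_j}$. The attractor $\Sigma$ of these maps is a Cantor set of dimension $d$. It lies in the interval $(-1,1)$ of the axis $\ell=\{0\}\times\mathbb Re_1$. The intervals $S_w(-1,1)$ of one generation are disjoint, so
$$\Sigma\subset S_w^{-1}\Sigma\subset\Sigma^*:=\Sigma\cup(\ell\setminus(-1,1)).\tag{3.1}$$

Fix $r_0$ with $\frac1{2(1-\theta)}<r_0<1$ and set
$$O=\{|X|<r_0\},\qquad\mathcal K=\overline O\setminus(S_+O\cup S_-O).$$
The compact set $\mathcal K$ misses $\Sigma^*$, and the Whitney regions $S_w\mathcal K$ cover $\overline O\setminus\Sigma$.

The *address* of a word is the point of the closed unit disc defined by
$$z_\emptyset=i,\qquad z_{w\pm}=\pm\tfrac12+\theta z_w.$$
Note that $\operatorname{Im}z_w=\theta^{|w|}$. For $\kappa>0$ and $L\ge2$, let
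$$\mathcal W_L=\{X:\ |X|\le L,\ \operatorname{dist}(X,\Sigma^*)\ge\kappa(1+|X|)\}.$$
A word $\alpha$ is *active at* $X$ if $S_\alpha^{-1}X\in\mathcal W_L$.

Given integers $k_0$ and $k$, let $\hat w$ be $w$ without its last $k_0$ letters. The *colour* $c(w)$ consists of $|w|\bmod k$ and the last $k$ letters of $w$. The *type* of $w$ consists of $|w|\bmod k$ and the last $k+k_0$ letters. If a word has fewer letters than requested, we take all of them.

**Lemma 3.1.** *Let $\mathcal K'$ be compact with $\mathcal K\subset\mathcal K'\subset\mathcal W_L$. There are $k_0\lesssim1$ and $k$ with $\theta^{-k}\eqsim L$ such that the following hold. All constants depend only on $\theta$, $r_0$, $\kappa$ and $\mathcal K'$.*

1. *If $X\in S_w\mathcal K'$, each word active at $X$ has the form $\hat wr$ with $|r|<k$. If $X\notin O$, each active word has length less than $k$. At every point there are $O(L^d)$ active words, and their colours are distinct.*
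2. *There is $c_0>0$ such that words of the same colour with $|z_w-z_{w'}|\le c_0/L$ have the same type.*
3. *We have $(S_{\hat wr}^{-1}S_w\xi,\,z_{\hat wr})=\mu_r(\xi,z_w)$ for an affine map $\mu_r$. This map and the colour $c(\hat wr)$ depend only on $r$ and the type of $w$. If $m=1$ and $|r|<k$, the Lipschitz constant of $\mu_r$ is $O(L)$.*

*Proof.* If $\alpha$ is active at $X$, then (3.1) gives
$$\operatorname{dist}(X,\Sigma)\eqsim\theta^{|\alpha|}+|X-S_\alpha0|\lesssim L\theta^{|\alpha|}.$$
For $X\in S_w\mathcal K'$, we also have $\operatorname{dist}(X,\Sigma)\eqsim\theta^{|w|}\gtrsim|X-S_w0|$. Thus $|S_\alpha0-S_w0|\lesssim\theta^{|w|}$.

If $\alpha\ne w$ have a longest common prefix of length $j$, this distance is at least $(\frac12-\theta)\theta^j$. So $j\ge|w|-k_0$ for a suitable $k_0$. This means $\alpha=\hat wr$, and the displayed estimate gives $\theta^{-|r|}\lesssim L$. For $X\notin O$, use $\operatorname{dist}(X,\Sigma)\gtrsim1$ instead. No word is active at a point of $\Sigma$. There are fewer than $2^k\eqsim L^d$ words $r$ with $|r|<k$, and for fixed $\hat w$ the colour of $\hat wr$ determines $r$. This proves 1.

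If $w\ne w'$ have a longest common suffix of length $j$, then $|z_w-z_{w'}|\ge(\frac12-\theta)\theta^j$. This proves 2.

For 3, write $w=\hat ws$. Then $S_{\hat wr}^{-1}S_w=S_r^{-1}S_s$, and $z_{\hat wr}$ is an affine function of $z_w$, determined by $r$ and $s$, with slope $\theta^{|r|-|s|}$. ∎

Let $(e_c)$ be an orthonormal basis indexed by the finitely many colours. For a smooth vector-valued $\Phi(X,z)$ with $X$-support in $\mathcal W_L$, define the *Whitney sums*
$$[\Phi]_j(X)=\sum_\alpha\theta^{j|\alpha|}\,e_{c(\alpha)}\otimes\Phi(S_\alpha^{-1}X,z_\alpha).$$
Off $\Sigma$, the sum is locally finite and its terms are pointwise orthogonal. There we have $\nabla[\Phi]_j=[\nabla\Phi]_{j-1}$ and $\partial_t[\Phi]_j=[\partial_t\Phi]_{j-m}$. For $\xi\in\mathcal K'$,
$$\theta^{-j|w|}[\Phi]_j(S_w\xi)=\sum_{|r|<k}\theta^{j(|\hat wr|-|w|)}\,e_{c(\hat wr)}\otimes\Phi(\mu_r(\xi,z_w)).\tag{3.2}$$
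The right-hand side is a smooth function of $(\xi,z_w)$, and this function depends only on the type of $w$.

## 4. Singular sets of quasilinear parabolic systems

Here $(n,m)=(1,2)$. As in Section 2, we look for $u=v_x$ with $v_t=Av_{xx}$. This requires $v_t\cdot v_{xx}>0$, so we first prescribe that quantity. Let $\Omega=((-3,1)\times(-1,1))\setminus\Sigma$.

**Lemma 4.1.** *There are non-negative $f,g\in C_c^\infty(\Omega)$, with $f\ge1$ on $\mathcal K$, such that*
$$D:=f-g+\theta^{-2}g\circ S_+^{-1}+\theta^{-2}g\circ S_-^{-1}$$
*is a uniform limit of functions $\phi_t\cdot\phi_{xx}$, with $\phi$ smooth, vector valued and supported in one compact subset of $\Omega$.*

*Proof.* Let $\mathcal C$ be the set of all such limits. It is a convex cone, because components can be concatenated. For real $G\in C_c^\infty(\Omega)$, $c\in\mathbb R$ and $\phi=\lambda^{-1}Ge^{i\lambda(x+ct)}$, regarded as $\mathbb R^2$-valued,
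$$\phi_t\cdot\phi_{xx}=-\tfrac12(\partial_t-2c\,\partial_x)G^2+\lambda^{-2}G_tG_{xx}.$$
Every non-negative $e\in C_c^\infty(\Omega)$ is a $C^1$-limit of squares $(\chi\sqrt{e+\delta})^2$, with $\chi$ a cut-off. Hence $-Z\cdot\nabla_{t,x}e\in\mathcal C$ for every vector $Z$ with positive time component. Letting that component tend to zero, we get $\partial_xJ\in\mathcal C$ for all $J\in C_c^\infty(\Omega)$.

Choose $f$ with support in $(-1,1)^2\setminus\Sigma$. Each point of that set can be reached from $\{-1<t<0\}$ by a segment within the set along which $t$ increases. A partition of unity therefore gives $f=\sum f_j$, with $f_j\ge0$, and vectors $Z_j$ such that each $f_j(\cdot+Z_j)$ is supported in $\{-1<t<0\}$ and
$$f_j-f_j(\cdot+Z_j)=-Z_j\cdot\nabla_{t,x}\int_0^1f_j(\cdot+sZ_j)\,ds\in\mathcal C .$$

Since $2\theta<1$, we can choose $g\geq0$ with support in $\{-3<t<-2\}$ and $(1-2\theta)\iint g=\iint f$. Let $D_1$ be $D$ with $f$ replaced by $\sum f_j(\cdot+Z_j)$. It remains to show $D_1\in\mathcal C$.

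The function $D_1$ is supported in $\{t<0\}$ and has integral zero. Its negative part precedes its positive part in time. Hence $E(t)=-\int_{-3}^t\int D_1$ is non-negative and compactly supported in $(-3,0)$. Take $0\le b\in C_c^\infty(-1,1)$ with integral $1$. Then $D_1+E'b$ has mean zero in $x$, so $D_1=\partial_xJ-\partial_t(Eb)$ with $J\in C_c^\infty(\Omega)$. ∎

**Theorem 4.2.** *Let $n\ge1$ and $d\in(0,1)$. There are $N$, a smooth, symmetric, uniformly accretive $A:\mathbb R^N\to\mathbb R^{N\times N}$, and a bounded weak solution of (1.2) on $[-3,\infty)\times\mathbb T^n$ with singular set $\Sigma\times\mathbb T^{n-1}$. This set lies in $\{t=0\}$ and has dimension $n-1+d$. The solution is discontinuous at each of its points.*

*Proof.* Adding dummy variables, we may assume $n=1$.

*Step 1: a linear system.* Take $\chi_0,\chi_1\in C_c^\infty(\Omega)$ with $\chi_0=1$ near $\mathcal K$ and $\chi_1=1$ near $\mathcal K':=\operatorname{supp}\chi_0$. Fix $\kappa$ and $L$ so that $\mathcal W_L$ contains $\operatorname{supp}\chi_1$ and the compact set from Lemma 4.1. Let
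$$\Phi(X,z)=\bigl(\phi(X),\ \epsilon x\chi_0(X),\ \epsilon\chi_1(X)\,(xt,\ x^2/2,\ xz)\bigr).$$
Given $\eta>0$, we can choose $\phi$ and $\epsilon>0$ so that $|\Phi_t\cdot\Phi_{xx}-D|\le\eta$ for $|z|\le1$. On $\mathbb R\times\mathbb T$, put
$$v=\bigl(Me^{-t}\cos x,\ Me^{-t}\sin x,\ [\Phi]_1\bigr),\qquad u=v_x .$$
The copies of $g$ telescope, and we obtain
$$v_t\cdot v_{xx}\ge M^2e^{-2t}-g+\sum_\alpha\theta^{-2|\alpha|}f\circ S_\alpha^{-1}-\eta\,\mathbf 1_\Omega\sum_{\alpha\text{ active}}\theta^{-2|\alpha|}.$$
Take $\eta$ small and $M$ large. By Lemma 3.1, $v_t\cdot v_{xx}$ is then positive off $\Sigma$, and at least $\frac12\theta^{-2|w|}$ on $S_w\mathcal K$.

For vectors with $E\cdot E'>0$, the matrix
$$\mathcal A(E,E')=I-\frac{E\otimes E}{|E|^2}+\frac{E'\otimes E'}{E\cdot E'}$$
is symmetric and positive definite, and maps $E$ to $E'$. It is homogeneous of degree zero in $(E,E')$. So $B=\mathcal A(v_{xx},v_t)$ is smooth off $\Sigma$, equals $I$ for $t\ge1$, and satisfies $v_t=Bu_x$.

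The function $u$ is bounded for $t\geq-3$. Since $\sum_j(2\theta)^j<\infty$, the Whitney sums in $u_x$ and $v_t$ converge in $L^2$. Hence $u_t=(Bu_x)_x$ in the weak sense.

*Step 2: $B$ is a smooth function of $u$.* Let $\mathcal G$ be the compact closure of $u(([-3,\infty)\times\mathbb T)\setminus\Sigma)$. We claim that near each $p\in\mathcal G$ there is a smooth symmetric positive definite $A_p$ with $B(X)=A_p(u(X))$ whenever $u(X)$ is near $p$. A partition of unity then yields $A$, equal to $I$ away from $\mathcal G$.

The first two components $u^0$ of $u$ form a diffeomorphism from $\mathbb R\times\mathbb T$ onto $\mathbb R^2\setminus\{0\}$. Let $p^0$ be the corresponding part of $p$. If $p^0=0$, take $A_p=I$. If $0\ne p^0\notin u^0(\Sigma)$, take $A_p=B\circ(u^0)^{-1}$.

In the remaining case, $p=\lim u(S_{w_j}\xi_j)$ with $\xi_j\in\mathcal K$ and all $w_j$ of one type, hence of one colour $c$. The last five real entries of the block $c$ of $u(S_{w_j}\xi_j)$ are $\epsilon(1,\xi_j,z_{w_j})$.

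If $u(X)$ is near $p$, the first of these five entries is non-zero. So $X=S_w\xi$ with $c(w)=c$ and $\xi\in\mathcal K'$, and the other four entries equal $\epsilon(\xi,z_w)$. By Lemma 3.1(2), $w$ has the same type as the $w_j$.

Now (3.2) and $\theta^{|w|}=\operatorname{Im}z_w$ show that $\theta^{|w|}(v_{xx},v_t)(X)$ is a fixed smooth function of $(\xi,z_w,u^0(X))$, and therefore of $u(X)$. Its two halves have inner product at least $1/2$ at $p$. Composing with $\mathcal A$ proves the claim.

Finally, $|u(S_w\xi)-u(S_w\xi')|\ge\epsilon|\xi-\xi'|$ for all $w$ and all $\xi,\xi'\in\mathcal K\cap\ell$. So $u$ is discontinuous at every point of $\Sigma$. ∎

## 5. Singular sets of minimizers

Here $(n,m)=(3,1)$. By a *null Lagrangian* we mean a linear combination $Q$ of $2\times2$ minors on $\mathbb R^{l\times3}$. We write $Q(\cdot,\cdot)$ for its symmetric bilinear form. Recall that $\operatorname{div}DQ(\nabla\phi)=0$ for every Lipschitz map $\phi$.

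### 5.1. Prescribing the kernel of a null Lagrangian

**Lemma 5.1.** *Each $X_0\notin\Sigma^*$ has a neighbourhood $\mathcal O$ and a constant $\kappa>0$ with the following property. Let $h\in C_c^\infty(\mathcal O)$ and let $L$ be large. Then $\mathcal O\subset\mathcal W_L$, and there are a null Lagrangian $Q$ and a smooth matrix field $\varpi$ supported in $\mathcal W_L$ such that $\phi=\operatorname{div}\varpi$ satisfies*
$$\bigl\|Q(\nabla\phi(X),\nabla\phi(Y))-h(X)h(Y)\bigr\|_{C^2(\mathbb R^4\times\mathbb R^4)}\le C_hL^{-3}.$$

*Proof.* Write $X_0=(t_0,x_0)$. There is a two-dimensional subspace $P_0\subset\mathbb R^3$, not containing $e_1$, such that $\{t_0\}\times(x_0+P_0)$ misses $\Sigma^*$. This is clear if $t_0\ne0$. If $t_0=0$, take a plane through $x_0$ that crosses $\ell$ in a gap of $\Sigma^*$.

Let $\mathcal P$ be a small closed neighbourhood of $P_0$ in the sphere of oriented planes. Let $\mathcal O=I\times B$, with $I$ a small interval about $t_0$ and $B$ a small open ball about $x_0$. The open set
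$$\mathcal U=\bigcup_{P\in\mathcal P}(2B+P)$$
is star-shaped about $x_0$ and contains an open cone with vertex $x_0$. By transversality, $\operatorname{dist}(X,\Sigma^*)\ge\kappa(1+|X|)$ on $I\times\mathcal U$ for some $\kappa>0$.

Put $K(X,Y)=h(X)h(Y)$. The two time variables are only parameters below, so we omit them. All estimates hold for time derivatives too.

*Step 1: one plane.* Let $e,e^\perp$ be a positive orthonormal basis of $P$. The matrix $\omega^P=e\otimes e^\perp-e^\perp\otimes e$ does not depend on this choice. Put $\Box_P=\sum\omega^P_{ij}\partial_{x_i}\partial_{y_j}$ and
$$T_PK(x,y)=\frac1{4\pi^2}\lim_{\delta\to0}\iint_{\substack{\xi,\eta\in P\\|\xi\wedge\eta|>\delta}}\frac{K(x+\xi,y+\eta)}{\xi\wedge\eta}\,d\eta\,d\xi .$$
For $\xi=re$ we have $\xi\wedge\eta=r\,\eta\cdot e^\perp$. The $\eta$-integral is thus $1/r$ times a truncated Hilbert transform of a test function, and is $O(1/r)$ uniformly. So the limit exists and is $O((1+|x|)^{-1})$. We may exchange the roles of $\xi$ and $\eta$, and $T_P$ commutes with derivatives. Therefore
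$$|\partial^\nu T_PK(x,y)|\lesssim_\nu(1+|x|+|y|)^{-1}.\tag{5.1}$$

To compute $\Box_PT_PK=T_P\Box_PK$, use polar coordinates $\xi=re$ and write
$$\Box_P=\partial^x_e\partial^y_{e^\perp}-\partial^x_{e^\perp}\partial^y_e .$$
The second term integrates to zero in $\eta$, and the first is a derivative in $r$. Hence
$$\Box_PT_PK(x,y)=-\frac1{4\pi^2}\int_{|e|=1}\mathrm{p.v.}\!\int_P\frac{\partial^y_{e^\perp}K(x,y+\eta)}{\eta\cdot e^\perp}\,d\eta\,de=K(x,y).$$
The last equality is Radon's inversion formula in the plane $P$.

*Step 2: averaging over planes.* Let $\Psi$ be the average of $\omega^PT_PK$ over $P\in\mathcal P$. It is a smooth antisymmetric matrix field, supported in $\mathcal U\times\mathcal U$, with
$$\mathcal D\Psi:=\sum_{i,j}\partial_{x_i}\partial_{y_j}\Psi_{ij}=K .$$
The value $T_PK(x,y)$ vanishes unless both $x$ and $y$ lie in $B+P$. The planes with this property have measure $O((1+|x|+|y|)^{-1})$. Together with (5.1), this gives
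$$|\partial^\nu\Psi(x,y)|\lesssim_\nu(1+|x|+|y|)^{-2}.\tag{5.2}$$

*Step 3: compact support and finite rank.* Multiply $\Psi$ by smooth cut-offs at scale $L$ in $x$ and in $y$. We obtain $\Psi^L$, supported in $\mathcal U_L\times\mathcal U_L$, where $\mathcal U_L=\mathcal U\cap B(x_0,L/2)$. By (5.2),
$$\|\mathcal D\Psi^L-K\|_{C^2}\lesssim L^{-3}.\tag{5.3}$$
Approximate each $\Psi^L_{ij}$, $i<j$, within $L^{-3}$ in $C^4$ by a finite sum of products $f(X)g(Y)$. We take each factor to be a function in $C_c^\infty(I)$ times a function in $C_c^\infty(\mathcal U_L)$.

We can also make the factors have mean zero in space. Let $b_L=L^{-3}b((\cdot-x_0)/L)$ be a bump of integral $1$ supported in $\mathcal U_L$, and apply $f\mapsto f-b_L\int f\,dx$ in both variables. By (5.2), the integral of our kernel in one space variable is $O(L)$ in $C^4$, and the integral in both is $O(L^4)$. Since $\|\nabla b_L\|_{C^2}\lesssim L^{-4}$, estimate (5.3) is preserved. As $\mathcal U_L$ is connected, each factor is now the divergence of a field in $C_c^\infty(I\times\mathcal U_L)$.

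A product $f(X)g(Y)$ in the entry $(i,j)$, with its negative in the entry $(j,i)$, contributes
$$\partial_if(X)\,\partial_jg(Y)-\partial_jf(X)\,\partial_ig(Y)$$
to $\mathcal D\Psi^L$. Symmetrizing in $X,Y$ preserves (5.3). It turns this expression into the bilinear form of a minor of $\nabla(f,g)$. Let $\phi$ list all the factors, and let $Q$ be the sum of these minors. ∎

### 5.2. Extension

The next lemma is a variant of the extension arguments in [ŠY00, Gho02, MS16].

**Lemma 5.2.** *Let $F_0$ be smooth near a compact set $\mathcal G$ in a Euclidean space, with $D^2F_0>0$ on $\mathcal G$. Suppose that $F_0(q)>F_0(p)+DF_0(p)(q-p)$ for all distinct $p,q\in\mathcal G$. Then $F_0$ agrees near $\mathcal G$ with a smooth uniformly convex function on the whole space.*

*Proof.* There are $\lambda>0$ and a bounded open $V\supset\mathcal G$ such that
$$F_0(q)\ge F_0(p)+DF_0(p)(q-p)+\lambda|q-p|^2,\qquad p,q\in\overline V .$$
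This follows from Taylor's formula for nearby pairs and from compactness for the others.

For arbitrary $q$, let $F_1(q)$ be the supremum of the right-hand side over $p\in\overline V$. Then $F_1=F_0$ on $V$, and $F_1-\lambda|\cdot|^2$ is convex and Lipschitz. The mollifications $F_1^\epsilon$ are therefore uniformly convex, with Hessian at least $2\lambda$, and converge to $F_0$ in $C^2_{\rm loc}(V)$. Take $\chi F_0+(1-\chi)F_1^\epsilon$, where $\chi\in C_c^\infty(V)$ equals $1$ near $\mathcal G$ and $\epsilon$ is small. ∎

### 5.3. Minimizers and monotone parabolic systems

Recall that $O=(-r_0,r_0)\times B(0,r_0)$, and that $\Sigma\subset O\cap\{t=0\}$ has dimension $d$.

**Theorem 5.3.** *Let $d\in(0,1)$. There are $N$ and a Lipschitz map $u:\overline O\to\mathbb R^N$, smooth off $\Sigma$, such that $\nabla u(0,\cdot)$ is discontinuous at every point of $\Sigma$ and the following hold.*

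1. *There is a smooth uniformly convex $F:\mathbb R^{N\times3}\to\mathbb R$ such that each $u(t,\cdot)$ minimizes $\int_{B(0,r_0)}F(\nabla u)$ for its boundary values.*
2. *There is a smooth $\mathbf a:\mathbb R^{N\times3}\to\mathbb R^{N\times3}$, with $D\mathbf a$ uniformly accretive, such that $u$ is a weak solution of (1.3) in $O$.*

*Consequently, for $n\ge3$, every number in $(n-3,n-2)$ is the dimension of the singular set of a solution of (1.4), and of a solution of (1.3) with smooth initial data.*

*Proof.* The last assertion follows by adding dummy variables, with the Laplacian acting in them.

*Step 1: the construction.* Cover $\mathcal K$ by finitely many neighbourhoods from Lemma 5.1. Choose cut-offs $\chi_j$ supported in them so that every point of $\mathcal K$ has some $\chi_j$ equal to $1$. Let $h=(\chi_j,X\chi_j)_j$ and $\mathcal K'=\operatorname{supp}h$. For $z\in\mathbb C$, write $\mathbf z=(1,\operatorname{Re}z,\operatorname{Im}z)$. For $\xi\in\mathcal K$, $\xi'\in\mathbb R^4$ and $|z|,|z'|\le2$, we have
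$$|h(\xi)|\ge1,\qquad|\mathbf z\otimes h(\xi)-\mathbf z'\otimes h(\xi')|\gtrsim\min\{1,\ |\xi-\xi'|+|z-z'|\}.\tag{5.4}$$

Apply Lemma 5.1 to each component of $h$ and take direct sums. This gives $Q$ and $\phi=\operatorname{div}\varpi$ such that the symmetric kernel
$$\mathcal E\bigl((X,z),(Y,z')\bigr)=(\mathbf z\cdot\mathbf z')\bigl[Q(\nabla\phi(X),\nabla\phi(Y))-h(X)\cdot h(Y)\bigr]$$
is $O(L^{-3})$ in $C^2$ for $|z|,|z'|\le2$. Here $h$, $\kappa$ and $\mathcal K'$ do not depend on $L$. Define
$$u=[\mathbf z\otimes\phi]_1,\qquad H=[\mathbf z\otimes h]_0 .$$
The series for $u$ converges uniformly, and its partial sums have uniformly bounded derivatives by Lemma 3.1(1). So $u$ is Lipschitz, and it is smooth off $\Sigma$. Let $\mathbf Q$ be the direct sum of copies of $Q$, one for each colour and each entry of $\mathbf z$.

*Step 2: proof of (1.5).* Let $X,Y\in\overline O\setminus\Sigma$, and put
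$$\delta=|H(X)-H(Y)|,\qquad\Delta=\mathbf Q(\nabla u(X)-\nabla u(Y))-\delta^2 .$$
Each colour active at $X$ or $Y$ contributes at most four values of $\mathcal E$ to $\Delta$. Hence $|\Delta|\lesssim L^{d-3}$. Let $c_1>0$ be a small constant independent of $L$. If $\delta\ge c_1/L$, we obtain
$$|\Delta|\lesssim L^{d-1}\delta^2.\tag{5.5}$$

Now suppose $\delta<c_1/L$, and write $X=S_w\xi$ with $\xi\in\mathcal K$. Apply (5.4) in the block of colour $c(w)$. It shows that $Y=S_{w'}\xi'$, where $\xi'\in\mathcal K'$, $c(w')=c(w)$ and
$$|\xi-\xi'|+|z_w-z_{w'}|\lesssim\delta.\tag{5.6}$$
For $c_1$ small, $w$ and $w'$ have the same type by Lemma 3.1(2). Put $m_r=\mu_r(\xi,z_w)$ and $m_r'=\mu_r(\xi',z_{w'})$. Then (3.2) gives
$$\Delta=\sum_{|r|<k}\bigl[\mathcal E(m_r,m_r)-2\mathcal E(m_r,m_r')+\mathcal E(m_r',m_r')\bigr].\tag{5.7}$$
Each bracket is a mixed second difference, and $|m_r-m_r'|\lesssim L\delta$. Thus $|\Delta|\lesssim L^d\,L^{-3}(L\delta)^2$, which is (5.5) again.

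We now fix $L$ so large that $|\Delta|\le\delta^2/2$, and allow constants to depend on $L$. From (3.2), (5.6) and the boundedness of $\nabla u$, we get $|\nabla u(X)-\nabla u(Y)|\lesssim\delta$. Therefore
$$\mathbf Q(\nabla u(X)-\nabla u(Y))\eqsim\delta^2\eqsim|\nabla u(X)-\nabla u(Y)|^2.\tag{5.8}$$
By (5.4) and (5.8), the oscillation of $\nabla u$ on $S_w\mathcal K\cap\{t=0\}$ is bounded below uniformly in $w$. This proves the asserted discontinuity.

*Step 3: the set of gradients.* Let $\mathcal G$ be the compact closure of $\nabla u(\overline O\setminus\Sigma)$. By (5.8), $\mathbf Q(p-q)>0$ for distinct $p,q\in\mathcal G$. We claim that, near each $p\in\mathcal G$, the set $\mathcal G$ lies in a smooth submanifold $M_p$ on whose tangent space at $p$ the form $\mathbf Q$ is positive definite.

Write $p=\lim\nabla u(S_{w_j}\xi_j)$, where $\xi_j\in\mathcal K$, all $w_j$ have one type, and $(\xi_j,z_{w_j})\to(\xi,z)$. Let $\Theta$ be the smooth map on the right of (3.2) for $\nabla u$ and this type. Then $p=\Theta(\xi,z)$.

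If $\nabla u(Y)$ is near $p$, then (5.8) and (5.6) show that $Y=S_{w'}\xi'$, with $w'$ of this type and $(\xi',z_{w'})$ near $(\xi,z)$. So $\nabla u(Y)=\Theta(\xi',z_{w'})$.

The estimate of (5.7) did not use that $z_w$ and $z_{w'}$ are addresses. Together with (5.4), it gives
$$\mathbf Q\bigl(\Theta(\xi,z)-\Theta(\xi',z')\bigr)\gtrsim|\xi-\xi'|^2+|z-z'|^2$$
for all $(\xi',z')\in\mathbb R^4\times\mathbb C$ near $(\xi,z)$. Hence $\Theta$ is an immersion there, and the image $M_p$ of a small neighbourhood has the claimed properties.

*Step 4: the functional.* Multiply $\operatorname{dist}(\cdot,M_p)^2$ by a non-negative cut-off that equals $1$ at $p$ and has small support. The result $\rho_p$ is smooth and non-negative, and vanishes on $\mathcal G$. So $D\rho_p=0$ and $D^2\rho_p\ge0$ on $\mathcal G$.

By Step 3, $D^2(\mathbf Q+\Lambda_p\rho_p)>0$ near $p$ for large $\Lambda_p$. By compactness, some finite sum $F_0=\mathbf Q+\sum\Lambda_p\rho_p$ has positive definite Hessian on all of $\mathcal G$. For $p,q\in\mathcal G$,
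$$F_0(q)-F_0(p)-DF_0(p)(q-p)=\mathbf Q(q-p).$$
Lemma 5.2 provides a smooth uniformly convex $F$ with $DF=D\mathbf Q$ on $\mathcal G$. For each $t$, it follows that
$$\operatorname{div}DF(\nabla u)=\operatorname{div}D\mathbf Q(\nabla u)=0\qquad\text{in }B(0,r_0).$$
Convexity gives assertion 1.

*Step 5: the parabolic system.* Since $\phi=\operatorname{div}\varpi$, we have $\partial_tu=\operatorname{div}R$, where
$$R=[\mathbf z\otimes\partial_t\varpi]_1=[(\operatorname{Im}z)\,\mathbf z\otimes\partial_t\varpi]_0 .$$
If $\nabla u(Y)$ is near $p\in\mathcal G$, then (3.2) and Step 3 show that $R(Y)$ is a fixed smooth function of $\Theta^{-1}(\nabla u(Y))$. Extend this function smoothly off $M_p$ and use a partition of unity. We get $R=\mathbf b(\nabla u)$ on $O\setminus\Sigma$, with $\mathbf b$ smooth and compactly supported. For large $\Lambda$, the field $\mathbf a=\Lambda DF+\mathbf b$ has uniformly accretive derivative, and $\operatorname{div}\mathbf a(\nabla u)=\partial_tu$. This proves assertion 2. ∎

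**Remark 5.4.** The gradient $G=\nabla u(0,\cdot)$ solves $\operatorname{div}(D^2F(G)\nabla G)=0$, column by column. So the bound $n-2$ is also optimal for the quasilinear elliptic systems of [GM68]. By (5.4) and (5.8), $|\nabla G|\gtrsim\theta^{-|w|}$ on $S_w\mathcal K\cap\{t=0\}$, whence $\nabla G\notin L^{3-d}$. The Meyers exponent is thus arbitrarily close to $2$ even for coefficients coming from a smooth variational problem.

**Remark 5.5.** In Theorems 4.2 and 5.3, the number $N$ is large and depends on $d$. We do not determine the largest singular set for fixed $N$, and we do not claim that $\mathbf a$ is a gradient. The ellipticity ratios tend to infinity as $d\uparrow1$, as the partial regularity theorems require.

### AI disclosure

This paper was written by an AI system.
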